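\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\inc}{\mathsf{inc}}
\newcommand{\dec}{\mathsf{dec}}
\newcommand{\inn}{\mathsf{in}}
\newcommand{\out}{\mathsf{out}}
\DeclareMathOperator{\eff}{eff}
\DeclareMathOperator{\bal}{bal}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Id}{Id}

\title{Reachability in Stacks of Counters is Decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
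Pushdown vector addition systems with states (PVASS) form the first level of a hierarchy of storage mechanisms that alternates between building stacks and adding counters.
We prove that reachability is decidable on every level, in Hyper-Ackermann time.
This completes the classification of the graph monoids with a decidable reachability problem.
For PVASS with $d$ counters, our procedure runs in $\FF_{\omega^{d+1}}$, which improves the known bound $\FF_{\omega^{d+3}}$.
\end{abstract}

\section{Introduction}

There are two standard ways to enlarge the storage of an automaton.
One adds a counter that must stay non-negative and cannot be tested for zero.
The other builds a stack whose entries are copies of the old storage.
Counters alone give vector addition systems with states (VASS).
A stack of letters followed by counters gives PVASS.
Guttenberg, Keskin, and Meyer~\cite{GKM} recently proved that PVASS reachability is decidable, in $\FF_{\omega^{d+3}}$ for $d$ counters.
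The two operations can, however, alternate any number of times.
For example, a stack of counter vectors next to further counters models recursive programs with both local and global counters.
We show that reachability is decidable for all these mechanisms, in Hyper-Ackermann time.
For PVASS, our proof gives the bound $\FF_{\omega^{d+1}}$.

This hierarchy is the missing case in Zetzsche's study of valence systems~\cite{Zet}, where a storage mechanism is specified by a graph.
He proved that reachability is undecidable unless the graph is a transitive forest, and decidable for the transitive forests that do not contain PVASS.
He also showed that the remaining graphs are as expressive as the hierarchy above, which he calls $\mathsf{SC}^+$.
To our knowledge, only its first level was known to be decidable.
Our result says that transitive forests are exactly the decidable graphs.

\medskip\noindent\textbf{Techniques}:
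The first idea is to prove a closure theorem instead of analyzing a machine model.
We call a language \emph{tame} if, when its letters are read as monotone counter relations that can be approximated by linear sets, the resulting relation can be approximated as well.
Adding counters preserves tameness almost by definition.
We prove that a grammar with tame sets of right-hand sides generates a tame language.
This accounts for building stacks.
It also strengthens the induction hypothesis: a counter that is small at recursive calls can be moved into the right-hand sides as a local counter.

The second idea concerns pumping.
To find out which calls can pump their counters, one needs the behavior of the other calls, which is what is being computed.
We resolve this circularity by a backward saturation.
It maintains an upward-closed set of calls known to be pumpable, and evaluates these calls by linear algebra.
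When the set is stable, all other calls are covered by the induction hypothesis.
This takes the place of the Karp--Miller trees, coverability grammars, Rackoff bounds, and witness trees of~\cite{GKM}.

\medskip\noindent\textbf{Related Work}:
VASS reachability is decidable by the KLMST decomposition~\cite{Mayr,Kos,Lam} and is Ackermann-complete~\cite{LS19,CO,Ler21}.
Before~\cite{GKM}, decidability was extended to nested zero tests~\cite{Rei}, finite-index grammars~\cite{AG}, and one-dimensional PVASS~\cite{BC}.
There is recent progress on thin one-dimensional grammars~\cite{XF} and on branching VASS~\cite{BLS}.
For graph groups, our classification is due to Lohrey and Steinberg~\cite{LoSt}.
The best lower bound for PVASS is Ackermann, and Hyper-Ackermann-completeness has been conjectured~\cite{BC}.
We do not close this gap.

We build on two papers in particular.
The notion of approximation and its closure under finite automata (Proposition~\ref{prop:aut}) are due to Guttenberg, Czerwi\'nski, and Lasota~\cite{GCL}.
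We reprove the closure because we need a uniform relativized time bound.
From~\cite{GKM} we take vertical pumping, the rearrangement of cycles into a wide tree, and the idea that calls with large counters obey linear algebra while those with small counters call for a saturation.
We use no result of~\cite{GKM}.
Grammars over a language class go back to van Leeuwen~\cite{vL} and were applied to valence systems in~\cite{LoSt,Zet}.
Our saturation adapts the backward coverability algorithm~\cite{ACJT}.

\medskip\noindent\textbf{Structure}:
Section~\ref{sec:outline} states the results and reduces them to one proposition about grammars.
Sections~\ref{sec:iter} and~\ref{sec:pump} prove that proposition, and Section~\ref{sec:compl} bounds the running time.
The appendix proves the basic lemmas on approximations and tame languages.

\section{Proof Outline}\label{sec:outline}

Let $\Gamma$ be a finite undirected graph, possibly with loops.
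Its \emph{graph monoid} has generators $a_v,\bar a_v$ for each vertex $v$.
The relations are $a_v\bar a_v=1$ and the commutation of generators that belong to adjacent vertices, where a looped vertex is adjacent to itself.
Let $\Id(\Gamma)$ be the set of words equal to $1$.
\emph{Reachability for $\Gamma$} asks whether a given regular language meets $\Id(\Gamma)$.
An unlooped vertex is a non-negative counter, and a looped vertex is an integer counter.
We call $\Gamma$ a \emph{transitive forest} if, with loops deleted, it has no induced path or cycle on four vertices.
The classes $\FF_\alpha$ are the fast-growing complexity classes~\cite{Sch}.

\begin{theorem}\label{thm:main}
Reachability for $\Gamma$ is decidable if and only if $\Gamma$ is a transitive forest.
For transitive forests it is in $\FF_{\omega^\omega}$, even if $\Gamma$ is part of the input.
\end{theorem}

\begin{theorem}\label{thm:pvass}
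Reachability for PVASS with $d\ge1$ counters is in $\FF_{\omega^{d+1}}$.
\end{theorem}

The undecidability in Theorem~\ref{thm:main} is~\cite[Theorem 3.1]{Zet}.
We prove the upper bounds.
All closure statements below are effective.

\subsection{Approximations}

For $P\subseteq\Z^n$, let $P^*$ be the set of finite sums of elements of $P$, and let $\Z P$ be the lattice that $P$ generates.
For a finite list $P$, let $\Sigma P$ be its sum and put $P^+=\Sigma P+P^*$.
We write $\ri C$ for the relative interior of a cone $C$.

\begin{definition}
A linear set $b+P^*$ \emph{fits} $A\subseteq\Z^n$ if for all $v\in b+P^*$ and $h\in P^+$ there is a \emph{threshold} $k_0$ with $v+kh\in A$ for all $k\ge k_0$.
An \emph{approximation} of $A$ is a finite family of linear sets that fit $A$ and together cover $A$.
We call $A$ \emph{approximable} if we have a procedure that, given a semilinear \emph{query} $\Phi$, returns an approximation of $A\cap\Phi$.
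\end{definition}

An approximation is empty exactly when the set is, so approximable sets have decidable emptiness and membership.

\begin{lemma}\label{lem:closure}
Approximable sets include the semilinear sets.
They are closed under finite unions, finite products, intersections with semilinear sets, and images under integer affine maps.
\end{lemma}

\begin{lemma}\label{lem:cone}
For a non-empty approximable $\Lambda$ we can compute $\Z\Lambda$ and a polyhedral cone $C$ with $\Lambda\subseteq C\subseteq\spn\Lambda$ such that the following hold.
\begin{enumerate}
\item[(a)] If $t\in\Z\Lambda$ and $h\in\Z\Lambda\cap\ri C$, then $t+kh\in\Lambda^*$ for all large $k$.
\item[(b)] If $P\subseteq C$ is finite, then either $P^+\subseteq\ri C$, or we can compute an integer linear form $\lambda$ that vanishes on $P$, is non-negative on $\Lambda$, and is positive on some element of $\Lambda$.
\end{enumerate}
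\end{lemma}

\subsection{Tame Languages}

A \emph{relation} with $d$ counters and $m$ outputs is a set of triples $(x,y,z)\in\N^d\times\N^d\times\N^m$.
A triple says that marking $x$ can become $y$ while emitting $z$.
Composition of relations adds the outputs.
A relation is \emph{monotone} if with $(x,y,z)$ it contains $(x+e,y+e,z)$ for all $e\in\N^d$.
A \emph{valuation} assigns a monotone approximable relation to each letter of an alphabet, with common $d$ and $m$.
It extends to words by composition and to languages by union.
We write $\sem L$ for the resulting monotone relation.

\begin{definition}
A language $L$ is \emph{tame} if $\sem L$ is effectively approximable for every valuation.
\end{definition}

\begin{proposition}[Automata]\label{prop:aut}
Regular languages are tame.
\end{proposition}

A \emph{tame grammar} has finitely many non-terminals and gives each non-terminal $X$ a tame language $L_X$ over terminals and non-terminals.
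The words in $L_X$ are the \emph{frames} of $X$, and the productions are $X\to w$ with $w\in L_X$.
Let $\Lin_X$ be the set of sentential forms derived from $X$ in one or more steps, where each step after the first rewrites a non-terminal introduced by the previous step.

\begin{lemma}\label{lem:tame}
Tame languages are closed under substitution by tame languages, intersection with VASS reachability languages, rational transductions, and restriction to the words whose Parikh vector lies in an approximable set.
In a tame grammar, each $\Lin_X$ is tame.
\end{lemma}

The \emph{standard valuation} has letters $\inc_i,\dec_i$ that increment and decrement counter $i\le d$, and \emph{output letters} $o_j$ that emit the $j$-th unit vector.
We write $\inc^x$ for $\inc_1^{x(1)}\cdots\inc_d^{x(d)}$, and similarly $\dec^x$ and $o^z$.
A monotone approximable relation $R$ is the standard value of
\[
\langle R\rangle=\{\dec^x\,\inc^y\,o^z\mid(x,y,z)\in R\},
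\]
and $\langle R\rangle$ is tame by Proposition~\ref{prop:aut} and Lemma~\ref{lem:tame}.
For a grammar over the standard letters, let $R_X$ be the standard value of the language generated by $X$.
The core of the paper is this.

\begin{proposition}[Grammars]\label{prop:gram}
In a tame grammar over the standard letters, each $R_X$ is approximable.
\end{proposition}

Given any valuation $a\mapsto R_a$, we can substitute $\langle R_a\rangle$ for $a$ in the frames.
Hence \emph{every language generated by a tame grammar is tame}.

\begin{proof}[Proof of decidability in Theorems~\ref{thm:main} and~\ref{thm:pvass}]
A PVASS generates a context-free language of counter operations, and finite sets of frames are tame.
So PVASS reachability is a membership query for some $R_X$.

For Theorem~\ref{thm:main}, it suffices to show that $\Id(\Gamma)$ is tame, because we can then intersect with a regular language and test emptiness.
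We use induction on the number of vertices.
The empty graph gives $\{\varepsilon\}$.
A non-empty transitive forest has a vertex $v$ adjacent to all others, or it is disconnected~\cite{Wolk}.

In the first case, a word equals $1$ if and only if its projections to $v$ and to the rest both do.
So we insert $a_v,\bar a_v$ arbitrarily into the words of $\Id(\Gamma-v)$.
We then impose a one-counter VASS if $v$ is unlooped, and a Parikh constraint if it is looped.

In the second case, the monoid is the free product of the monoids of two smaller graphs $\Gamma_1,\Gamma_2$.
Take the tame grammar with productions $S\to\varepsilon$ and $S\to Sa_1S\cdots a_nS$ for $a_1\cdots a_n\in\Id(\Gamma_1)\cup\Id(\Gamma_2)$.
Every generated word equals $1$.
Conversely, by the normal form for free products, a non-empty word equal to $1$ has a maximal block from one factor that equals $1$.
The word without this block is generated, by induction on the length.
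Its derivation has a leaf $S\to\varepsilon$ at every position, and there we insert the block.
\end{proof}

\section{Iteration Lemma}\label{sec:iter}

We prove Proposition~\ref{prop:gram} by induction on $d$, then on the number of non-terminals, and last on a dimension defined below.
This section reduces the task to a question about pumping.

\subsection{Reductions}\label{sec:red}

A \emph{derivation tree} carries a frame at each node, with one child per occurrence of a non-terminal.
A \emph{context} $X\Rightarrow^*uYv$ is a derivation tree with one unexpanded leaf $Y$, its \emph{hole}.
A \emph{run tree} is a derivation tree together with an execution of its word on the counters.
A node of a run tree with non-terminal $Y$ has a \emph{triple} $(x,y,z)\in R_Y$, which describes its subtree, and a \emph{label} $(Y,x,y)$.

We first make the grammar \emph{transparent}.
Each frame of $X$ gets a new initial output letter $o_X$.
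We put a new output letter $o_{X,a}$ behind each counter letter or non-terminal $a$, and replace each old output letter $a$ by $o_{X,a}$.
The old outputs are a linear image of the new ones.
The output vector $z$ of a multiset of frames now bounds its total length.
It also determines linearly the \emph{effect} $\eff(z)$ on the counters and the \emph{balance} $\bal(z)$.
The balance counts, for each non-terminal, its occurrences minus its frames.
Let $\Lambda$ be the approximable set of output vectors of single frames.
The last induction parameter is $\dim\spn\Lambda$.

We use the following form of~\cite[Theorem 3.1]{Esp}, where $e_X$ is the unit vector of $X$.

\begin{lemma}[Esparza]\label{lem:esp}
Let $D$ be a finite multiset of frames in which every rewritten non-terminal is reachable from $X$ through frames of $D$.
If the balance of $D$ is $-e_X$, then $D$ can be assembled into a derivation tree for $X$.
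If the balance is $0$, it can be assembled into a context $X\Rightarrow^*uXv$.
\end{lemma}

For $d=0$, it follows that $R_X$ consists of the $z\in\Lambda^*$ that have balance $-e_X$ and satisfy a connectivity condition on their support.
Both conditions are semilinear, and $\Lambda^*$ is approximable by Proposition~\ref{prop:aut}.
This is the base case.

Let $d\ge1$.
Queries to $\Lambda$ tell us which non-terminals are productive and which call each other.
If one is unproductive, we delete it and use induction.
If the grammar is not strongly connected, we treat a bottom component by induction, substitute $\langle R_Y\rangle$ for each of its non-terminals $Y$, and treat the rest by induction.
If no frame has two occurrences of non-terminals, then $R_X=\sem{\Lin_X}$ with the non-terminals valued $\emptyset$.
So we may assume that the grammar is productive, strongly connected, and has a \emph{branching} frame, one with two such occurrences.
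We can then compute a number $c$ such that, for all $X$ and $Y$, there are derivations
\begin{equation}\label{eq:short}
X\Rightarrow^*uYv,\qquad X\Rightarrow^*uYu'Xv,\qquad X\Rightarrow^*uXv'Yv,
\end{equation}
each with at most $c$ terminal letters.

\subsection{Splitting the Query}\label{sec:split}

Let $C$ be the cone for $\Lambda$ from Lemma~\ref{lem:cone}.
The relation $R_X$ is contained in the monotone semilinear relation
\[
Z_X=\{(x,y,z)\in\N^{2d+m}\mid z\in C\cap\Z\Lambda,\ y-x=\eff(z),\ \bal(z)=-e_X\}.
\]
Given a query $\Phi$, we split $\Phi\cap Z_X$ into linear sets and treat each set $b+P^*$ separately.
It suffices to achieve one of two goals:
\begin{enumerate}
\item[(G1)] show that $b+P^*$ fits $R_X$, or
\item[(G2)] construct an approximable subset of $R_X$ that contains $R_X\cap(b+P^*)$.
\end{enumerate}

Apply Lemma~\ref{lem:cone}(b) to the output parts of $P$, and suppose it yields a form $\lambda$.
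Then $\lambda$ has a constant value $K$ on the outputs in $b+P^*$.
A run tree with its triple in this set therefore has at most $K$ frames with $\lambda>0$.
Restricting the grammar to the frames with $\lambda=0$ lowers $\dim\spn\Lambda$, so the relations $R^0_Y$ of the restricted grammar are approximable.
Let $R^{j+1}_Y=\sem{\Lin_Y}$, with each non-terminal $Y'$ valued $R^j_{Y'}$.
Then $R^j_Y\subseteq R^{j+1}_Y\subseteq R_Y$.
Moreover, $R^j_Y$ covers all run trees with at most $j$ frames with $\lambda>0$: follow the path from the root to one such frame, and apply induction to the subtrees off this path.
So $R^K_X$ achieves (G2).

Otherwise, every $h=(x_h,y_h,z_h)\in P^+$ is a \emph{direction}, by which we mean
\[
h\ge0,\qquad z_h\in\Z\Lambda\cap\ri C,\qquad y_h-x_h=\eff(z_h),\qquad\bal(z_h)=0.
\]
A label has $2d$ \emph{coordinates}, namely $(i,\inn)$ for $x(i)$ and $(i,\out)$ for $y(i)$.
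All $h\in P^+$ vanish on the same set $T$ of coordinates, and all labels from $b+P^*$ agree on $T$.
We fix this $T$ until the end of Section~\ref{sec:pump}.

\subsection{Iteration}

A context $Y\Rightarrow^*uY'v$ \emph{moves} the label $(Y,x,y)$ to $(Y',x',y')$ if two conditions hold.
On each counter $i$ with $(i,\inn)\in T$, the word $u$ leads from $x(i)$ to $x'(i)$ without going negative.
On each counter $i$ with $(i,\out)\in T$, the word $v$ leads from $y'(i)$ to $y(i)$ without going negative.
Coordinates outside $T$ are ignored.
A label is \emph{pumpable} if some context moves it to a label with the same non-terminal that is strictly larger on every coordinate in $T$.

Pumpability is upward closed.
A label that moves to a pumpable label is itself pumpable: make the move, repeat the pump often enough, and return to the first non-terminal using~\eqref{eq:short}.

\begin{lemma}[Iteration]\label{lem:iter}
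Let $h\in P^+$, and let $(x,y,z)\in Z_Y$ be such that $(Y,x,y)$ is pumpable.
Then $(x,y,z)+kh\in R_Y$ for all large $k$.
\end{lemma}

\begin{proof}
Let $Y\Rightarrow^*uYv$ be the pump, with output vector $\pi$.
Fix a finite set of frames that witnesses strong connectedness and includes a branching frame, and let $\pi_0$ be its output vector.
Using Lemma~\ref{lem:cone}(a), choose $M$ so large that $Mz_h-\pi-\pi_0\in\Lambda^*$ and that
\[
\alpha=Mx_h+\eff(u),\qquad\alpha'=My_h-\eff(v)
\]
are positive on every counter.
Positivity holds on $T$ because of the pump, and outside $T$ because of $M$.
Now $Mz_h-\pi$ is the output of a multiset $D$ of frames that contains the fixed frames, has balance $0$, and has effect $\alpha'-\alpha$.

In each residue class modulo $M$, fix a $k_0$ with $z+k_0z_h-\pi_0\in\Lambda^*$.
By Lemma~\ref{lem:esp}, there is a derivation tree $\tau$ for $Y$ with output $z+k_0z_h$.
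Put $(x_0,y_0)=(x,y)+k_0(x_h,y_h)$.
We construct a run for $k=k_0+jM$ with $j$ large.

By Lemma~\ref{lem:esp}, $D$ forms a context at every non-terminal.
The one at $Y$ contains a branching frame, and hence a node off the path to its hole, say with non-terminal $Y'$.
Let $r=\lceil\sqrt j\rceil$.
Nest $r$ copies of the context at $Y$ and put $\tau$ into the hole.
At the $r$ copies of the side node, insert $j-r$ copies of the context at $Y'$, at most $r$ at each.
Let $w$ be the derived word.
At any position of $w$, at most $2r$ copies of $D$ have been started but not finished.

The word $u^jwv^j$ is derivable from $Y$ and has output $z+kz_h$.
We execute it from $x+kx_h=x_0+jMx_h$.
On the counters with $(i,\inn)\in T$, the prefix $u^j$ is enabled because $u$ is a pump.
On the others, the value after $l$ copies of $u$ is $x_0+(j-l)Mx_h+l\alpha\ge j$, which suffices for large $j$.
We arrive at $x_0+j\alpha$.
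At a position of $w$ with $l$ finished copies of $D$, the marking is at least
\[
(j-l)\alpha+l\alpha'-O(\sqrt j)\ \ge\ j-O(\sqrt j)\ \ge\ 0 .
\]
After $w$ the marking is $y_0+j\alpha'$.
Symmetrically to $u^j$, the suffix $v^j$ leads from there to $y_0+jMy_h=y+ky_h$.
\end{proof}

So (G1) holds if the label of $b$ is pumpable.

\section{Up- and Down-Pumping}\label{sec:pump}

We give a procedure that either shows the label of $b$ to be pumpable or achieves (G2).
This completes the proof of Proposition~\ref{prop:gram}.

\subsection{Thin Runs}

We first identify run trees that the induction on $d$ can handle.
Fix $\gamma\in\N$.
A node with label $(Y,x,y)$ is \emph{$i$-small} if $x(i),y(i)\le\gamma$.
No run tree is $(\gamma,0)$-\emph{thin}.
A run tree is $(\gamma,r+1)$-\emph{thin} if there are a counter $i$ and a set $H$ of nodes, containing the root and closed under parents, such that for every node in $H$
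\begin{itemize}
\item at most one of its children in $H$ is not $i$-small, and
\item each of its children outside $H$ is the root of a $(\gamma,r)$-thin tree.
\end{itemize}
By induction, $(\gamma,r)$-thin trees are also $(\gamma,r+1)$-thin.

\begin{lemma}\label{lem:thin}
We can construct monotone approximable relations $\Theta^{\gamma,r}_X\subseteq R_X$, increasing in $\gamma$, that contain the triples of all $(\gamma,r)$-thin run trees for $X$.
\end{lemma}

\begin{proof}
Put $\Theta^{\gamma,0}_X=\emptyset$.
For the step from $r$ to $r+1$, fix a counter $i$.
We define a grammar without counter $i$, with non-terminals $(X,p,q)$ for $p,q\le\gamma$.
Let $\Lin_X'$ result from $\Lin_X$ by substituting, for each non-terminal $Y$, the language
\[
\langle\Theta^{\gamma,r}_Y\rangle\ \cup\ \{\dec_i^{p'}\,(Y,p',q')\,\inc_i^{q'}\mid p',q'\le\gamma\}.
\]
The frames of $(X,p,q)$ are the words of $\Lin'_X$ whose letters $\inc_i,\dec_i$ lead counter $i$ from $p$ to $q$, with these letters erased.
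They form a tame language by Lemma~\ref{lem:tame}.
The new grammar has $d-1$ counters, so its relations are approximable by induction.
Extend them by the identity on counter $i$ and use them to evaluate $\Lin'_X$.
Let $\Theta^{\gamma,r+1}_X$ be the union of the results over all $i$.

A triple of $(X,p,q)$, with the values $p$ and $q$ added on counter $i$, belongs to $R_X$.
This follows by induction on derivations, using that the relations $R_Y$ are monotone.
Hence $\Theta^{\gamma,r+1}_X\subseteq R_X$.

For the converse, take a thin tree with its $i$ and $H$.
From any node of $H$, follow the unique child in $H$ that is not $i$-small for as long as there is one.
The frames on this path give a word of $\Lin_X$.
Each remaining non-terminal of this word is an $i$-small node of $H$ or the root of a $(\gamma,r)$-thin tree.
By induction on the height, every $i$-small node of $H$ is therefore captured by the matching non-terminal $(Y,p,q)$, and the root is captured by $\Lin'_X$.
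\end{proof}

\subsection{Without an Integer Pump}\label{sec:nopump}

Let $E$ be the set of vectors $(\eff(u),-\eff(v))$, restricted to $T$, over all contexts $X\Rightarrow^*uXv$.
It is closed under addition.
It is also approximable, together with the sizes of the contexts, by the case $d=0$.
To see this, use three copies of each non-terminal, for the path to the hole and for its left and right side, and turn the counter letters on the two sides into distinct output letters.
An \emph{integer pump} is a context whose vector is positive on all of $T$.
A query to $E$ tells us whether one exists.

Suppose there is none.
By Lemma~\ref{lem:cone}(a), the cone for $E$ contains no positive vector.
By Farkas' lemma, we can compute a non-zero integer vector $\mu=(\mu_\inn,\mu_\out)\ge0$, supported on $T$, with $\mu\cdot E\le0$.
Let $|\mu|$ be the sum of its entries.

Consider a run tree with its triple in $b+P^*$, and let $B$ be the value of $\mu$ on the label of the root.
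This value does not depend on the tree.
Let $(Y,x,y)$ be the label of any node.
Closing the context from the root to this node with a context from~\eqref{eq:short} gives
\[
\mu_\inn\cdot x+\mu_\out\cdot y\le B+c|\mu|.
\]
Assume $\mu_\inn\ne0$, the other case being symmetric.
Plugging the subtree of the node into the second derivation of~\eqref{eq:short} gives $\mu_\inn\cdot(y-x)\le c|\mu|$.
Thus, for $\gamma=B+2c|\mu|$ and any $i$ with $\mu_\inn(i)>0$, all nodes are $i$-small.
So $\Theta^{\gamma,1}_X$ achieves (G2).

\subsection{With an Integer Pump}\label{sec:sat}

If an integer pump exists, we can compute a number $N$ such that every label with all $T$-coordinates at least $N$ is pumpable.
Let $U$ be the set of these labels.
We enlarge $U$ while keeping it upward closed, dependent only on the non-terminal and the coordinates in $T$, and consisting of pumpable labels.
We store $U$ by a finite set of generators and let $\beta$ be their largest entry.
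For a number $\gamma\ge\beta$ chosen below, define the valuation
\[
Q_Y=\Theta^{\gamma,2d}_Y\ \cup\ \{(x,y,z)\in Z_Y\mid(Y,x,y)\in U\}.
\]

A \emph{step} from $(Y,x,y)$ to $(Y',x',y')$ is a frame $uY'v$ of $Y$ such that $u$ leads from $x$ to $x'$ and $v$ leads from $y'$ to $y$, with the non-terminals in $u$ and $v$ valued by $Q$.
A step remains a step when the same non-negative vector is added to both labels.

\begin{lemma}\label{lem:sound}
If there is a step from a label to a label in $U$, then the first label is pumpable.
\end{lemma}

\begin{proof}
The step may use triples $(x_1,y_1,z_1)$ from the second part of $Q$, which need not belong to a run.
By Lemma~\ref{lem:iter}, we can replace each of them by a run with triple $(x_1,y_1,z_1)+kh$, where $h=\Sigma P$.
On a counter with $(i,\inn)\in T$, this run starts at $x_1(i)$ and ends at or above $y_1(i)$.
On a counter with $(i,\out)\in T$, it ends at $y_1(i)$ and starts at or above $x_1(i)$.
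So the resulting context moves the first label to one that is at least as large on $T$ as the second.
\end{proof}

Closing $U$ under steps will bound some coordinate along every path.
Thinness requires a counter that is bounded on \emph{both} sides of a call, and this needs a second saturation.
A \emph{left bypass} with parameters $(Y'',a,e)$, where $a\in[0,\beta]^d$ and $e\in\N^d$, is defined like a step, except that one occurrence of $Y''$ in $u$ is evaluated as $\dec^a\inc^e$.
A \emph{right bypass} evaluates one occurrence of $Y''$ in $v$ as $\dec^e\inc^a$.
The \emph{record} of a bypass from $(Y,x,y)$ consists of a finite part and a vector.
The finite part is the side together with $Y$, $Y''$, and $a$.
The vector is $(x,y)$ restricted to $T$, followed by $e$.
Records are comparable if their finite parts agree, and are then ordered componentwise.

We maintain a finite set $W$ of records, initially empty, and let $\gamma$ be the largest of $\beta$ and the entries in $W$.
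We apply the following rules, recomputing $\beta$, $\gamma$, and $Q$ each time, until neither applies.
\begin{enumerate}
\item[(S1)] If there is a step from a label outside $U$ into $U$, add this label to the generators of $U$ and reset $W$ to $\emptyset$.
\item[(S2)] If there is a bypass into $U$ whose record is not above a member of $W$, add the record to $W$.
\end{enumerate}
Steps and bypasses form approximable sets.
Indeed, a rational transduction marks the relevant occurrences and lets $u$ and $v$ act on two separate copies of the counters, and extra outputs record $e$.
So the rules are effective.
By Dickson's lemma, (S1) applies finitely often, and (S2) applies finitely often between two applications of (S1).
While $U$ is unchanged, $\gamma$ and $Q$ only grow.
Hence, at the end, every member of $W$ is the record of a bypass into $U$ for the final $Q$.

From now on $U$, $W$, $\beta$, $\gamma$, and $Q$ have their final values.
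For $S\subseteq T$, call a label \emph{$S$-blocked} if no label in $U$ agrees with it on the non-terminal and on $S$.
No label is $\emptyset$-blocked, and the labels outside $U$ are $T$-blocked.
Since the generators have entries at most $\beta$, we have:
\begin{equation}\label{eq:drop}
\text{an $S$-blocked label whose coordinate $s\in S$ exceeds $\beta$ is $(S\setminus\{s\})$-blocked.}
\end{equation}

\begin{lemma}\label{lem:blocked}
Consider a run tree in which all proper subtrees have their triples in $Q$.
If the root is $S$-blocked, then the tree is $(\gamma,|S|)$-thin.
\end{lemma}

\begin{proof}
We use induction on $|S|$.
First, children of $S$-blocked nodes are $S$-blocked.
Otherwise, raising the label of the child outside $S$ puts it into $U$.
Raising the label of the parent by the same vector gives a step into $U$.
Since (S1) does not apply, the raised label of the parent is in $U$, a contradiction.
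So all nodes are $S$-blocked.

Let $H$ consist of the nodes that, like all their ancestors, are not $S'$-blocked for any $S'\subsetneq S$.
If the root is not in $H$, we are done by induction.
Also by induction, a child outside $H$ of a node in $H$ is the root of a $(\gamma,|S|-1)$-thin tree.
By~\eqref{eq:drop}, the nodes of $H$ have all $S$-coordinates at most $\beta$.

As $S\neq\emptyset$, we may assume by symmetry that $S$ contains some $(i,\inn)$.
Let $\nu\in H$ have children $\sigma,\sigma'\in H$, with $\sigma$ to the left of $\sigma'$, and let $(Y'',x_\sigma,y_\sigma)$ be the label of $\sigma$.
We claim that $y_\sigma(i)\le\gamma$.
Then all children of $\nu$ in $H$ except the last are $i$-small, which proves the lemma.

Suppose $y_\sigma(i)>\gamma$.
Let $I=\{j\mid(j,\inn)\in S\}$.
Let $a$ and $e$ agree with $x_\sigma$ and $y_\sigma$, respectively, on $I$ and be zero elsewhere.
Note that $a\in[0,\beta]^d$.
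As $\sigma'\in H$, its label enters $U$ after adding some $\delta\ge0$ that vanishes on $S\setminus\{(i,\inn)\}$.
Let $e'$ be $e$ with $\delta(i,\inn)$ added to entry $i$.
In the frame of $\nu$, mark $\sigma'$, evaluate $\sigma$ as $\dec^a\inc^{e'}$, and evaluate the other children by their triples.
Raise the label of $\nu$ outside $S$, by $\delta$ and additionally by $y_\sigma$ on the inputs outside $I$.
This is a left bypass into $U$.

Since (S2) does not apply, $W$ contains a record below the record of this bypass.
Its parameters are $(Y'',a,e'')$ with $e''\le e'$ and $e''(i)\le\gamma<e(i)$, so $e''\le e$.
It stems from a bypass into $U$ whose initial label is at most the label of $\nu$ on $S$.
In that bypass, replace $\dec^a\inc^{e''}$ by the triple of $\sigma$, which is in $Q$, and raise the initial input marking by $x_\sigma$ outside $I$.
The triple of $\sigma$ is then enabled, and it leaves every counter at least as high as $\dec^a\inc^{e''}$ did.
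We obtain a step into $U$ from a label that is at most the label of $\nu$ on $S$.
Since (S1) does not apply, this label is in $U$.
As $U$ is upward closed, $\nu$ is not $S$-blocked, a contradiction.
\end{proof}

By induction on the height, every run tree now has its triple in $Q$.
If the label of the root is in $U$, this holds because $R_Y\subseteq Z_Y$.
Otherwise, the root is $T$-blocked, and Lemmas~\ref{lem:blocked} and~\ref{lem:thin} apply.

If the label of $b$ is in $U$, then it is pumpable and (G1) holds.
If not, no label from $b+P^*$ is in $U$, so $\Theta^{\gamma,2d}_X$ achieves (G2).
This proves Proposition~\ref{prop:gram}.\qed

\section{Complexity}\label{sec:compl}

\subsection{Cost of Loops}

We represent an approximable set by the term that constructs it.
A \emph{cost function} is an increasing $f$ with $f(n)\ge2^n$.
A set has \emph{cost} $f$ if the following holds whenever $n$ bounds the sizes of the term and the query: the answer takes at most $f(n)$ steps, and the thresholds for vectors $v,h$ of size at most $n$ are at most $f(n)$.
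The bound on thresholds lets us find an element of a non-empty set, by testing the points $b+k\Sigma P$ for membership.
Define
\[
J_0(f)(n)=f^{n+1}(n),\qquad J_{k+1}(f)(n)=J_k^{\,n+1}(f)(n),
\]
where exponents denote iteration.
With $F_0(n)=n+1$, the fast-growing functions satisfy $F_{\omega^k\cdot e}=J_k^e(F_0)$.
We use three estimates.

\begin{enumerate}
\item[(E1)] A constant number of nested loops, each with elementarily many rounds in the size of its data, and with a body of cost $f$, has cost $J_0^{O(1)}(f)$.
This covers operations on semilinear sets.
It also covers Lemmas~\ref{lem:closure} and~\ref{lem:cone}, whose recursions have depth at most the dimension and can be run level by level.
\item[(E2)] Suppose each round of a loop has cost $f$ and finds an element of $A\times\N^r$, for a finite set $A$, that is not above an earlier one.
Then the loop has cost $J_0^{O(r+1)}(f)$.
Indeed, as in~\cite{FFSS}, cover the remaining elements by boxes in which each coordinate is fixed or free.
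A round replaces one box by boxes with fewer free coordinates.
The numbers of boxes of each dimension decrease lexicographically, which amounts to $r+1$ nested bounded loops.
\item[(E3)] We have $J_k^e(f)(n)\le J_{k+1}(f)(n)$ for $e\le n$.
So an exponent $e$ that is elementary in the data computed so far can be absorbed by a constant number of applications of $J_{k+1}$.
\end{enumerate}
Thresholds obey the same estimates.
In Lemmas~\ref{lem:closure}, \ref{lem:cone}, and~\ref{lem:iter} and in Appendix~\ref{app:aut}, they result by elementary computations from given thresholds and from the sizes of finitely many frames, steps, and pumps.

\subsection{Cost of Tame Languages}

The recursion for Proposition~\ref{prop:aut} has depth $O((d+1)(d+m+1))$, independently of the number of states.
Each level uses (E1) and (E2) with $r\le d$.
A valuation of cost $g$ therefore leads to cost $J_0^{p(d)(m+1)}(g)$ for a polynomial $p$.

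We say that a tame language has \emph{order $\kappa$ in dimension $D$}, with \emph{weight} $s$ and \emph{base cost} $f$, if every valuation with at most $D$ counters, $m$ outputs, and cost $g\ge f$ leads to cost $J_\kappa^{s(m+1)}(g)$.
Weights count towards the size of a term.
Regular languages have order $0$ in every dimension.

The constructions for Lemma~\ref{lem:tame} preserve the order and change the weight elementarily.
A substitution adds weights.
A Parikh constraint adds one output per letter, and its cost joins the base cost.
Neither needs more counters.
To obtain order $\kappa$ in dimension $D$, a rational transduction needs its argument in dimension $D+2$, intersection with a $k$-counter VASS needs dimension $D+k+2$, and $\Lin_X$ needs dimension $2D+2$.

\subsection{Cost of Grammars}

\begin{lemma}\label{lem:cost}
There are numbers $D_d=2^{O(d+1)}$ with the following property.
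Let a grammar have $d$ counters, $m$ outputs, and $k$ non-terminals, and let its frames have order $\kappa$ in dimension $D_d$ with base cost $f$.
\begin{enumerate}
\item[(a)] For $d=0$, the relations $R_X$ have cost $J_\kappa^e(f)$, with $e$ elementary in the size of the grammar's term.
\item[(b)] For $d\ge1$, they have cost $J_{\kappa+d}^{(m+1)e}(f)$, with $e$ elementary in $d$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $d=0$, we evaluate the frames and apply Proposition~\ref{prop:aut} once.
This gives (a).

Let $d\ge1$.
The recursive calls with the same $d$ only apply substitutions and Parikh constraints to the frames, so they keep the dimension.
Lemma~\ref{lem:thin} applies a bounded number of constructions from Lemma~\ref{lem:tame}, one of which doubles the dimension.
So $D_d=2D_{d-1}+O(1)$ suffices.

Consider one induction step.
Let $g$ bound the base cost and the cost of the relations obtained from recursive calls with the same $d$.
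We go through the remaining work.
\begin{itemize}
\item Computing $\Lambda$, $E$, and $c$ costs $J_\kappa^{e'}(g)$ for an elementary $e'$.
The relation $R^K_X$ needs $K$ nested evaluations of languages $\Lin_Y$ and costs $J_\kappa^{Ke'}(g)$.
By (E3), both are within $J_{\kappa+1}^{O(1)}(g)$.
\item Passing from $\Theta^{\gamma,r}$ to $\Theta^{\gamma,r+1}$ uses grammars with $d-1$ counters whose terms have size elementary in $\gamma$ and the current data.
By induction and (E3), this takes a constant number of applications of $J_{\kappa+d}$.
Hence $Q$, the steps, and the bypasses have cost $J_{\kappa+d}^{O(d)}(g)$, uniformly in $\gamma$.
\item The saturation consists of two nested loops of type (E2) with $r\le3d$, and adds $O(d)$ applications of $J_0$.
With each generator of $U$ we keep a bound on the size of its pump.
In Lemma~\ref{lem:sound}, this bound results from the output of the step, the earlier bounds, and the thresholds of Lemma~\ref{lem:iter}, so it grows within the cost of one round.
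\end{itemize}
Thus one induction step costs $J_{\kappa+d}^{O(d)}(g)$.

It remains to count the steps with the same $d$.
Splitting off a bottom component divides the non-terminals between two grammars, and the exponents of the two calls add up.
So at most $2k$ grammars arise from splitting or deleting non-terminals.
For each, $\dim\spn\Lambda$ decreases at most as often as there are outputs.
Making a grammar transparent multiplies $m+1$ by $O(k(d+k))$, and this happens at most $k$ times in succession.
This gives (b).
\end{proof}

\begin{proof}[Proof of the bounds in Theorems~\ref{thm:main} and~\ref{thm:pvass}]
The grammar of a PVASS has finitely many frames, so $\kappa=0$ and we can take $f=F_2=J_0^2(F_0)$.
By Lemma~\ref{lem:cost}, the running time is at most
\[
J_d^{\,e}(F_2)(e)\ \le\ J_d^{\,e+2}(F_0)(e)\ \le\ F_{\omega^{d+1}}(e+2)
\]
for some $e$ elementary in the input size.
This proves Theorem~\ref{thm:pvass}.

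Lemma~\ref{lem:cost} also shows that the language of a tame grammar has order $\kappa+d$ in dimension $d\ge1$ if its frames have order $\kappa$ in dimension $D_d$.
The construction of $\Id(\Gamma)$ has depth linear in the number of vertices, and each level raises the required dimension at most exponentially.
So the order and weight of $\Id(\Gamma)$ in any fixed dimension are bounded by a tower function of the number of vertices.
The running time is then $F_{\omega^\omega}$ of a primitive recursive function of the input size.
This proves Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusion}

Tame languages are closed under adding counters and under building stacks.
This decides reachability for all transitive forests, and so determines exactly which graph monoids are decidable.
It also lowers the bound for PVASS from $\FF_{\omega^{d+3}}$ to $\FF_{\omega^{d+1}}$.

The exact complexity of PVASS reachability remains open between Ackermann and Hyper-Ackermann.
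Computing approximations cannot lead below Hyper-Ackermann.
An approximation of a finite set has to list its elements, and PVASS have finite reachability sets of Hyper-Ackermannian size~\cite{LPS}.
An Ackermann upper bound would therefore have to decide reachability without describing the reachability set.

\appendix

\section{Approximable Sets}

A linear set that fits $A$ lies in the affine hull of $A$, since each of its points is on a line through two points of $A$ or is itself in $A$.
So an approximation of $A\cap(b+P^*)$ consists of linear sets of dimension at most $\dim\spn P$.

\begin{proof}[Proof of Lemma~\ref{lem:closure}]
Semilinear sets, unions, and intersections are immediate.
For an affine image, query the preimage of $\Phi$ and map the answer.

Consider $A=A_1\times\dots\times A_r$ and a linear query $q+Q^*$.
We process tuples of linear sets $b_i+P_i^*$ that fit $A_i$, starting with all tuples from approximations of the $A_i$.
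For a tuple, consider the system $(b_i+P_iu_i)_i=q+Qw$ with unknowns $u_i,w$ over $\N$.
Its solutions form a finite union of sets $s+H^*$, where $H$ lists the minimal non-zero solutions of the homogeneous system.

Suppose $\Sigma H$ is positive on all unknowns in the $u_i$.
Then each vector of $H^+$ induces a vector of $P_i^+$ for every $i$.
So the images of the sets $s+H^*$ fit $A\cap(q+Q^*)$, and we output them.

Otherwise, for some $i$, the periods on which $\Sigma H$ is positive form a proper sublist $P_i'$ of $P_i$.
This sublist has a smaller span.
If not, a positive multiple of a missing period would be an integer combination of $P_i'$, and we could modify a large multiple of $\Sigma H$ into a homogeneous solution that uses this period.
The unknowns of the missing periods take finitely many values.
So the relevant points of $b_i+P_i^*$ lie in finitely many sets $b'+P_i'^*$.
We replace $b_i+P_i^*$ by the members of approximations of the sets $A_i\cap(b'+P_i'^*)$ and continue.
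The sum of the dimensions in the tuple decreases.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cone}]
We first obtain an approximation of $\Lambda$ whose bases lie in $\Lambda$.
Given a member $b+P^*$, find $k$ with $b'=b+k\Sigma P\in\Lambda$.
Then $b'+P^*$ fits $\Lambda$.
The semilinear set $(b+P^*)\setminus(b'+P^*)$ has smaller dimension, an observation of Leroux~\cite{Ler13}.
Indeed, suppose it contained $q+Q^*$ with $\spn Q=\spn P$.
Then $\Sigma Q$ would lie in the relative interior of the cone of $P$, so a multiple of it would lie in $P^+$.
Adding this multiple to $q$ often enough would lead into $b'+P^*$, a contradiction.
We approximate $\Lambda$ on each linear part of the difference and recurse.

Let $b_j+P_j^*$ be the resulting sets, and let $C$ be the cone generated by all bases and periods.
The periods are differences of elements of $\Lambda$, so the bases and periods generate $\Z\Lambda$.

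For (a), some multiple $Mh$ equals $\sum_j(n_jb_j+h_j)$ with $n_j\ge1$ and $h_j\in P_j^+$.
Write $t=\sum_j(a_jb_j+t_j)$ with $a_j\in\Z$ and $t_j\in\Z P_j$.
Then
\[
t+kMh=\sum_j\bigl((kn_j+a_j-1)\,b_j+(b_j+t_j+kh_j)\bigr).
\]
For large $k$, the coefficients are non-negative and $b_j+t_j+kh_j\in\Lambda$.
Apply this to $t+lh$ for $0\le l<M$.

For (b), if $\Sigma P\in\ri C$ then $P^+\subseteq\ri C$.
Otherwise $\Sigma P$ lies on a facet of $C$, and we take a form $\lambda\ge0$ on $C$ that defines this facet.
\end{proof}

\section{Automata}\label{app:aut}

\begin{proof}[Proof of Proposition~\ref{prop:aut}]
Consider a finite automaton whose edges carry non-empty monotone approximable relations.
Let $R$ be the relation of its paths from state $p$ to state $q$.
A \emph{transition} is an edge together with a triple $(x,y,z)$ from its relation, and its \emph{value} is $(y-x,z)$.
By monotonicity, every path of transitions can be executed from a large enough marking.
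We use induction on $d$ and then, following~\cite{LS19}, on the largest dimension $r\le d+m$ of the span of the cycle values in a strongly connected component.

The relation $R$ is a finite union of compositions of single edges and of relations of components.
By Lemma~\ref{lem:closure}, we may assume that the automaton is strongly connected and has an edge.
The \emph{vector} of a transition from $p'$ to $q'$ is its value followed by $e_{q'}-e_{p'}$.
Let $\Lambda$ be the set of these vectors, and let $C$ be its cone from Lemma~\ref{lem:cone}.
Extend the query on $(x,y,z)$ by the vector $t=(y-x,z,e_q-e_p)$, require $t\in C\cap\Z\Lambda$, and split the result into linear sets $b+P^*$.
We achieve (G1) or (G2) from Section~\ref{sec:split} for the projection of each.
Apply Lemma~\ref{lem:cone}(b) to the $t$-parts of $P$.

\emph{Case 1: there is a form $\lambda$.}
The runs in question use at most some number $K$ of transitions with $\lambda>0$.
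Restrict the edges to the transitions with $\lambda=0$, which keeps them monotone.
On cycles, $\lambda$ is a linear function of the value.
It is positive on some cycle of the automaton and zero on all cycles of the restriction, so $r$ drops.
Composing at most $K$ edges with at most $K+1$ relations of the restricted automaton achieves (G2).

\emph{Case 2: the $t$-parts of $P^+$ lie in $\ri C$.}
Let $I$ be the set of counters on which the $x$-parts of $P$ vanish, and let $\xi\in\N^I$ be the constant value of $x$ there.
We look for an \emph{up-pump}, a cycle at $p$ that can be executed from $\xi$ on the counters in $I$ and increases all of them.

Let $U$ be the upward closure of $(p,\xi+\mathbf 1)$ among the pairs of a state and a vector in $\N^I$.
While a transition leads from outside $U$ into $U$, add its source as a generator.
This terminates by Dickson's lemma.
If $(p,\xi)\in U$ at the end, we have an up-pump.

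Otherwise, let $\beta$ be the largest entry of a generator, and define $S$-blocked pairs for $S\subseteq I$ as in Section~\ref{sec:sat}.
By strong connectedness, no pair is $\emptyset$-blocked.
By monotonicity, successors of $S$-blocked pairs are $S$-blocked, and~\eqref{eq:drop} holds as before.
So in every run from $(p,\xi)$, some counter $i\in I$ is at most $\beta$ before and after each transition.
For each $i$, we store this counter in the states and restrict the edge relations accordingly.
The resulting automata have $d-1$ counters, and the union of their relations achieves (G2).
Symmetrically, we either achieve (G2) or find a \emph{down-pump} at $q$.

Suppose we have an up-pump $u$ and a down-pump $v$.
We show (G1) as in Lemma~\ref{lem:iter}.
Take $(x,y,z,t)\in b+P^*$ and $h\in P^+$.
Let $\pi$ be the total vector of $u$ and $v$, and let $\pi_0$ be that of a set with one transition per edge.
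Choose $M$ such that $Mt_h-\pi-\pi_0\in\Lambda^*$ and that $\alpha=Mx_h+\eff(u)$ and $\alpha'=My_h-\eff(v)$ are positive.
By Euler's theorem, $Mt_h-\pi$ is the vector of a cycle $w$ at $p$.
In each residue class modulo $M$, there is likewise a $k_0$ for which $t+k_0t_h$ is the vector of a path $\rho$ from $p$ to $q$.

For $k=k_0+jM$, execute $u^jw^j\rho\,v^j$ from $x+kx_h$.
For large $j$, the pumps are enabled by the argument in Lemma~\ref{lem:iter}.
After $u^jw^l$ with $l\le j$, the marking is at least $(j-l)\alpha+l\alpha'\ge j$, which enables $w$ and $\rho$.
The run ends in $y+ky_h$ and has output $z+kz_h$.
\end{proof}

\section{Tame Languages}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
\emph{Substitution.}
To evaluate $L$ with $L_a$ substituted for $a$, evaluate $L$ under the valuation $a\mapsto\sem{L_a}$.
This includes unions and concatenations.

\emph{VASS languages.}
Encode state $j$ of a VASS with $n$ states by two counters holding $(j,n-j)$.
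A transition subtracts the code of its source and adds the code of its target.
From a code, no other code can be subtracted, so the simulation is exact.
Take the product of the relation of each letter $a$ with the monotone relation of the $a$-labeled transitions, acting on new counters.
Evaluate $L$, fix the initial and final values of the new counters, and project them away.

\emph{Rational transductions.}
These are composed of regular substitutions, concatenations with regular languages, and intersections with regular languages.

\emph{Parikh constraints.}
Let each letter emit its own new output.
By Lemma~\ref{lem:closure}, we can require that the new outputs lie in the given approximable set and then project them away.

\emph{The languages $\Lin_X$.}
We fold the two sides of the path, as in~\cite{AG}.
Fix a valuation of the terminals and non-terminals with $d$ counters.
For non-terminals $Y,Y'$, define a relation with $2d$ counters as follows.
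It leads from $(x,y)$ to $(x',y')$ with output $z_1+z_2$ if some frame $uY'v$ of $Y$ has $(x,x',z_1)\in\sem u$ and $(y',y,z_2)\in\sem v$.
This relation is monotone.
It is approximable, because a rational transduction can mark one occurrence of $Y'$ and rename the letters of $v$ so that they act on a second copy of the counters.
We then exchange the initial and final values of the second copy.

Use these relations as the edges of an automaton on the non-terminals.
Then $(x,y,z)\in\sem{\Lin_X}$ if and only if a path from $X$ to some $Y$ leads from $(x,y)$ to some $(x',y')$ with an output $z'$ such that $(x',y',z-z')\in\sem{L_Y}$.
Proposition~\ref{prop:aut} and Lemma~\ref{lem:closure} finish the proof.
\end{proof}

\end{document}
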